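# A discontinuous homomorphism with dense range into a primitive Banach algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the dense range problem of automatic continuity theory in the negative. Let $P$ be the free monoid on countably many generators. We construct, in ZFC, an injective discontinuous homomorphism from $\ell^1(P)$ onto a dense subalgebra of a separable primitive Banach algebra. It comes from a representation on Hilbert space whose separating space contains Kakutani's weighted shift, and so does not consist of quasinilpotent operators.

## 1. Introduction

All algebras are complex, and $\rho$ denotes the spectral radius. The *separating space* of a homomorphism $\theta:A\to B$ between Banach algebras is
$$\mathfrak S(\theta)=\{b\in B:\ \theta(a_n)\to b\text{ for some sequence }a_n\to0\}.$$
It is zero exactly when $\theta$ is continuous. The following problem goes back to Rickart's work of 1950 [15]; see [5], [7, §5.1] and [18] for background.

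> **Dense range problem.** If $B$ is semisimple and $\theta(A)$ is dense in $B$, must $\theta$ be continuous? Equivalently, does the separating space of every homomorphism between Banach algebras consist of quasinilpotent elements?

### Previous results

The main general results are all positive.

* Rickart [15] proved continuity when $\theta$ has dense range and $B$ is strongly semisimple.
* Johnson [11] proved continuity when $\theta$ is surjective and $B$ is semisimple.
* Aupetit [2] proved that every element of $\mathfrak S(\theta)\cap\theta(A)$ is quasinilpotent; see also Ransford [14].
* Since $\rho(\theta(a))\le\|a\|$, an element of $\mathfrak S(\theta)$ is quasinilpotent if $\rho$ is continuous at it. Its spectrum is always connected and contains $0$; see [7, Chapter 5].

The discontinuous homomorphisms of Allan [1], and those of Dales [6] and Esterle [9] under the continuum hypothesis, have commutative domains. Their separating spaces therefore consist of quasinilpotents. Dixon [8] constructed a semisimple Banach algebra with a dense nil subalgebra. The problem, however, requires a homomorphism defined on the whole of a complete algebra. To my knowledge no counterexample was known, even under additional set-theoretic axioms.

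### New results

Let $P$ be the free monoid on $x_1,x_2,\dots$, and let $\mathbb C[P]\subset\ell^1(P)$ be its convolution algebras.

**Theorem.** *Let $A$ be a subalgebra of $\ell^1(P)$ containing $\mathbb C[P]$, with any complete algebra norm $\|\cdot\|_A$. For example, let $A=\ell^1(P)$.*

*(a) There are a separable Hilbert space $H$ and a unital homomorphism $\theta:A\to\mathcal B(H)$ such that $\mathfrak S(\theta)$ contains an operator of spectral radius $1$.*

*(b) There are a separable unital primitive Banach algebra $B$ and an injective discontinuous homomorphism $A\to B$ with dense range.*

Primitive algebras are semisimple, so both forms of the problem have a negative answer.

**Corollary.** *The answer is still negative when both $A$ and $B$ are required to be norm-closed algebras of Hilbert space operators.*

### Method

The guiding idea comes from Rodrigues and Solà-Morales [17], who built a stable map with unstable linearization from Kakutani's weighted shift $W$. At each small nonzero point, their map acts by an operator from a nilpotent class of shifts. The index of nilpotency depends on the point, and $W$ appears only in the limit at $0$.

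We make a homomorphism behave in this way. Each $\theta(a)$ is the sum of a diagonal operator and an element of a nilpotent algebra $\mathcal N_k$, where $k$ depends on $a$. Along a null sequence the values converge to $W\oplus0$.

The cutoff functions of [17] are neither linear nor multiplicative, so we need a substitute. We choose a basis for the noncommutative gradients of the elements of $\ell^1(P)$ over a suitable division ring, and use the finiteness of basis expansions (Sections 3 and 4). We then construct Hilbert norms, one dyadic scale at a time, in which all the resulting operators are bounded (Section 5).

Our derivatives are of the kind introduced by Fox [10]. The use of divisibility and of a transcendence basis to build discontinuous maps is modelled on the commutative constructions of Allan [1] and Dales [4].

## 2. Kakutani's shift

Let $I=\{0,1,2,\dots\}$. For $k\ge1$ write $i<_kj$ if $i<j$ and $\lfloor i/2^k\rfloor=\lfloor j/2^k\rfloor$.

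For an algebra $R$, let $\mathcal N_k(R)$ be the algebra of $I\times I$ matrices $z$ over $R$ such that
$$z_{ij}=0\ \text{ unless } i<_kj,\qquad z_{i+2^k,\,j+2^k}=z_{ij}.$$
Such a matrix is one strictly upper triangular $2^k\times2^k$ block, repeated down the diagonal. Every product of $2^k$ elements of $\mathcal N_k(R)$ vanishes, and $\mathcal N_k(R)\subset\mathcal N_{k+1}(R)$. Put $\mathcal N(R)=\bigcup_k\mathcal N_k(R)$.

Let $\nu(j)$ be the exponent of $2$ in $j$. We use Kakutani's example [16, p. 282] in the following form. The operator $W$ on $\ell^2(I)$ has entries
$$W_{j-1,j}=2^{1-\nu(j)}\qquad(j\ge1),$$
and all its other entries are zero. A product of $n$ consecutive positive integers is divisible by $n!$, so $\|W^n\|=2^{n-\nu(n!)}$. This equals $2$ when $n$ is a power of $2$.

Let $W_k$ be obtained from $W$ by deleting the entries with $\nu(j)\ge k$. Then
$$\rho(W)=1,\qquad W_k\in\mathcal N_k(\mathbb C),\qquad\|W-W_k\|=2^{1-k}.\tag{1}$$

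## 3. Algebras of formal series

### Small sets

An *ordered group* is a group with a total order invariant under multiplication on both sides. Free groups can be ordered [12, §6]. We use Neumann's lemma ([13]; see also [12, §14]), which says that the following hold in every ordered group.

* **(N1)** If $S_1,\dots,S_r$ are well ordered, then so is $S_1\cdots S_r$. Each group element has only finitely many factorizations $s_1\cdots s_r$ with $s_i\in S_i$.
* **(N2)** If $S$ is well ordered and all its elements are $>1$, then $S^*=\bigcup_{r\ge0}S^r$ is well ordered. Each group element lies in only finitely many $S^r$.

Consequently the complex formal series with well-ordered support form a ring, the Malcev–Neumann ring. In it, $(1-e)^{-1}=\sum_{r\ge0}e^r$ whenever $e$ is supported on elements $>1$.

Let $G\supset P$ be the free group on $x_1,x_2,\dots$, and let $\deg:G\to\mathbb Z$ be the homomorphism with $\deg x_n=n$. Order $G$ first by degree, and break ties by any fixed two-sided invariant order. Then $G$ is an ordered group. The set $P$ is well ordered, since its degrees are nonnegative and it has finitely many elements of each degree.

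For $S\subset G$, let $\operatorname{pre}S$ be the set of all initial segments of the reduced words in $S$, including the empty and the full segments. Call $S$ **small** if $\operatorname{pre}S$ is well ordered. In that case $\operatorname{pre}S$ is also small.

Let $\Gamma=G\times G^{\mathrm{op}}$, with product $(f,f')(g,g')=(fg,g'f')$. Order it lexicographically, comparing first coordinates first. It is an ordered group. For $Z\subset\Gamma$, let $\operatorname{row}Z$ be its projection to the first coordinate, and put $Z(f)=\{f':(f,f')\in Z\}$. Call $Z$ **small** if $\operatorname{row}Z$ and all the fibres $Z(f)$ are small.

In both groups, small sets are well ordered and finite sets are small. The sets $P$ and $P\times P$ are small.

**Lemma 1.** *In $G$ and in $\Gamma$, subsets, finite unions and finite products of small sets are small. If $S$ is small and all its elements are $>1$, then $S^*$ is small.*

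*Proof.* The claims about subsets and unions are clear. In $G$ the other claims follow from (N1), (N2) and the inclusions
$$\operatorname{pre}(SS')\subset\operatorname{pre}S\cup S\operatorname{pre}S',\qquad\operatorname{pre}(S^*)\subset\{1\}\cup S^*\operatorname{pre}S.$$

Let $Y,Z\subset\Gamma$ be small. Then $\operatorname{row}(YZ)=(\operatorname{row}Y)(\operatorname{row}Z)$. By (N1), each fibre of $YZ$ is a finite union of sets $Z(g)Y(f)$. So $YZ$ is small.

Suppose now that all elements of $Z$ are $>1$, and let $Z_0=\{1\}\times Z(1)$. Then $Z_0^*=\{1\}\times Z(1)^*$ is small. Hence $Y=(Z\setminus Z_0)Z_0^*$ is small, and all elements of $\operatorname{row}Y$ are $>1$. We have $Z^*=\bigcup_{r\ge0}Z_0^*Y^r$, so $\operatorname{row}(Z^*)=(\operatorname{row}Y)^*$ is small. By (N2), only finitely many of the small sets $Z_0^*Y^r$ contribute to any one fibre of $Z^*$. ∎

### The algebras $K$, $Q$ and $J$

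Let $K$ and $Q$ be the spaces of series with small support over $G$ and $\Gamma$, respectively. By Lemma 1 they are subalgebras of the Malcev–Neumann rings. Note that $\ell^1(P)$ is a subalgebra of $K$.

Let $J$ be a second copy of the vector space $Q$, in which the monomial $(f,f')$ is written $fpf'$. Define products of monomials by
$$g(fpf')=(gf)pf',\qquad(fpf')g=fp(f'g),\qquad(fpf')(gpg')=\begin{cases}fpg'&\text{if }f'g=1,\\0&\text{otherwise.}\end{cases}\tag{2}$$
These are the rules for composing operators on the vector space with basis $(\delta_t)_{t\in G}$, where $g\delta_t=\delta_{gt}$ and $p$ is the coordinate projection onto $\delta_1$. In particular they are associative.

For $q\in Q$ and $z\in J$, write $q\bullet z\in J$ for their product computed in $Q$. Thus $J$ is a free left $Q$-module of rank one, and $(g,g')\bullet z=gzg'$.

A family in $K$, $Q$ or $J$ is **summable** if the union of its supports is small and each monomial occurs in only finitely many members. Its sum is taken coefficientwise. A summable family may be regrouped arbitrarily, and its members may be multiplied by arbitrary scalars.

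**Lemma 2.** *Expansion by (2) makes $K\oplus J$ an associative algebra with ideal $J$. If $(y_\lambda)$ and $(z_\mu)$ are summable families, each in $K$ or in $J$, then $(y_\lambda z_\mu)$ is summable, with sum $(\sum y_\lambda)(\sum z_\mu)$.*

*Proof.* It suffices to show that, given two small sets of monomials, their nonzero products form a small set and each arises only finitely often. Associativity then follows from associativity for monomials.

If one of the sets lies in $G$, this follows from Lemma 1 and (N1). Suppose that both lie in $\Gamma$, and call them $Y$ and $Z$. The first coordinate $f$ of a nonzero product lies in $\operatorname{row}Y$. For fixed $f$, the equation $f'g=1$ has finitely many solutions with $f'\in Y(f)$ and $g\in\operatorname{row}Z$, by (N1). So the fibre of the set of products over $f$ is a finite union of sets $Z(g)$, and each of its elements arises finitely often. ∎

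### A countably dominated division ring

Absolute values of series, and inequalities between series, are taken coefficientwise. For $M\in Q$, let $M_{>1}$ be the part of $M$ supported on elements $>1$. Put $\Pi=\sum_{u,v\in P}(u,v)$.

Let $\mathcal M$ be the smallest subset of $Q$ that contains $\Pi$ and all $n\gamma$ (with $n$ a positive integer and $\gamma\in\Gamma$), and is closed under

* addition;
* the product of $Q$ and the product of $J$;
* the map $M\mapsto\sum_{r\ge0}(M_{>1})^r$.

By Lemmas 1 and 2 these operations take values in $Q$. The set $\mathcal M$ is **countable**, and its members have nonnegative coefficients. Put
$$Q_0=\{q\in Q:\ |q|\le M\text{ for some }M\in\mathcal M\},$$
and let $J_0$ be the corresponding subspace of $J$.

**Lemma 3.** *$Q_0$ is a division ring, and it contains every series supported in $P\times P$ with bounded coefficients. The space $J_0$ is a subalgebra of $J$, is invariant under multiplication by $\ell^1(P)$ on both sides, and is a free left $Q_0$-module of rank one under $\bullet$.*

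*Proof.* Everything except the existence of inverses is immediate from the definitions. Let $q\ne0$ satisfy $|q|\le M\in\mathcal M$. Let $\gamma$ be the least element of its support, with coefficient $c$. Then $q=c\gamma(1-e)$, where $e$ is supported on elements $>1$. For an integer $n\ge1/|c|$ we have $|e|\le(n\gamma^{-1}M)_{>1}$. Hence $q^{-1}=(\sum_re^r)c^{-1}\gamma^{-1}$ lies in $Q_0$. ∎

## 4. The algebraic construction

Identify $a\in K$ with the constant diagonal $I\times I$ matrix with entries $a$. Then $T_k=K\oplus\mathcal N_k(J)$ is an algebra, and $\mathcal N_k(J)$ is a nilpotent ideal in it. A family in $T_k$ is called summable if it is summable in each entry. Lemma 2 then applies to products in $T_k$. We shall construct homomorphisms into the subalgebra
$$T=\ell^1(P)\oplus\mathcal N(J_0)\subset\bigcup_kT_k.$$

A **perturbation** is a sequence $h=(h_n)_{n\ge1}$ in $\mathcal N(J_0)$ with only finitely many nonzero terms. Its terms lie in some $\mathcal N_k(J_0)$. Each $x_n+h_n$ is then invertible in $T_k$. Since $G$ is free, there is a group homomorphism $\varphi_h$ from $G$ to the units of $T_k$ with
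$$\varphi_h(x_n)=x_n+h_n.$$
It satisfies $\varphi_h(g)-g\in\mathcal N_k(J)$ for all $g\in G$, and it is unchanged if $k$ is increased.

The next lemma is the reason for using initial segments in the definition of small sets.

**Lemma 4.** *Let $h,h'$ be perturbations with terms in $\mathcal N_k(J_0)$. Let $Z\subset\Gamma$ be small, and let $(z_\lambda)$ be summable in $\mathcal N_k(J)$. Then the family*
$$\varphi_h(g)\,z_\lambda\,\varphi_{h'}(g'),$$
*indexed by $(g,g')\in Z$ and $\lambda$, is summable.*

*Proof.* For a letter $y=x_n^{\pm1}$ write $\varphi_h(y)=(1+c_y)y$ with $c_y\in\mathcal N_k(J)$. Only finitely many $c_y$ are nonzero. If $g=y_1\cdots y_l$ is reduced and $g_t=y_1\cdots y_t$, then
$$\varphi_h(g)=(1+g_0c_{y_1}g_0^{-1})\cdots(1+g_{l-1}c_{y_l}g_{l-1}^{-1})\,g.\tag{3}$$
The same holds for $h'$, with elements $c'_y$. Choose a small set $Y\subset\Gamma$ containing the supports of all entries of all the $c_y$, $c'_y$ and $z_\lambda$.

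Fix a matrix position. Using (3) and Lemma 2, expand that entry of every member of the family into products of monomials. Each term is a scalar multiple of
$$(u_1\alpha_1\,p\,\beta_1v_1)\cdots(u_s\alpha_s\,p\,\beta_sv_s)\,g',\tag{4}$$
where $s<2^k$ and $(\alpha_t,\beta_t)\in Y$. One of the factors, say the $r$th, comes from $z_\lambda$, and

* for $t<r$, $u_t$ is an initial segment of $g$ and $v_t=u_t^{-1}$;
* $u_r=g$ and $v_r=1$;
* for $t>r$, $u_t$ is an initial segment of $g'$ and $v_t=u_t^{-1}$.

Only finitely many terms of the whole expansion have the same data $r,s,g',(u_t,\alpha_t,\beta_t)_{t\le s}$. Indeed, the initial segments determine the factors chosen in (3), there are finitely many choices of intermediate matrix indices, and $\alpha_rp\beta_r$ occurs in only finitely many $z_\lambda$. There are finitely many pairs $(r,s)$, so we fix one.

The product (4) is nonzero only if
$$\beta_tv_tu_{t+1}\alpha_{t+1}=1\qquad(1\le t<s).\tag{5}$$
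It then equals $fpf'$, where $f=u_1\alpha_1$ and $f'=\beta_sv_sg'$. Put $U=\operatorname{pre}(\operatorname{row}Z)$. Then $f$ lies in the small set $U\operatorname{row}Y$.

Fix $f$. By (N1) there are finitely many possibilities for $(u_1,\alpha_1)$. Suppose that $u_1,\alpha_1,\beta_1,\dots,u_t,\alpha_t$ have been fixed, where $t<s$. Then $v_t$ is fixed, $\beta_t\in Y(\alpha_t)$ and $\alpha_{t+1}\in\operatorname{row}Y$. If $t<r$, then $u_{t+1}\in U$. If $t\ge r$, then $g=u_r$ is already fixed and $u_{t+1}\in\operatorname{pre}Z(g)$. All these sets are well ordered. By (N1), equation (5) leaves finitely many possibilities for $(\beta_t,u_{t+1},\alpha_{t+1})$.

By induction, for fixed $f$ there are finitely many possibilities for all the data other than $\beta_s$ and $g'$. For each possibility, $f'$ lies in the small set $Y(\alpha_s)v_sZ(g)$, and each $f'$ arises from finitely many pairs $(\beta_s,g')$. So the monomials that occur form a small set, and each occurs finitely often. ∎

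Given $h,h',k$ as in Lemma 4, we may therefore define
$$q\star z=\sum_{(g,g')}q(g,g')\,\varphi_h(g)\,z\,\varphi_{h'}(g')\qquad(q\in Q,\ z\in\mathcal N_k(J)).$$
Let $F_d$ consist of the $z\in\mathcal N_k(J)$ with $z_{ij}=0$ whenever $j-i<d$. Then $F_1=\mathcal N_k(J)$, $F_dF_{d'}\subset F_{d+d'}$ and $F_{2^k}=0$. We let $\bullet$ act on matrices entrywise.

**Lemma 5.** *The operation $\star$ makes $\mathcal N_k(J)$ a left $Q$-module. If $z\in F_d$, then $q\star z-q\bullet z\in F_{d+1}$.*

*Proof.* The operation is bilinear, $1\star z=z$, and $\gamma\star(\gamma'\star z)=(\gamma\gamma')\star z$ for $\gamma,\gamma'\in\Gamma$. Let $q,q'\in Q$. Two applications of Lemma 4 show that the family
$$q(\gamma)q'(\gamma')\;\gamma\star(\gamma'\star z)$$
is summable. Summing first over $\gamma'$ gives $q\star(q'\star z)$, by Lemma 2. Grouping by the value of $\gamma\gamma'$ gives $(qq')\star z$.

The last assertion holds when $q$ is a monomial, because $\varphi_h(g)-g$ and $\varphi_{h'}(g')-g'$ lie in $F_1$. It follows for all $q$ by summation. ∎

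For $a\in\ell^1(P)$ define
$$\partial_na=\sum_{u,v\in P}a(ux_nv)\,(u,v)\in Q_0,\qquad Da=(\partial_na)_{n\ge1}.$$
We regard $Da$ as an element of the **left** $Q_0$-vector space of all sequences in $Q_0$.

**Lemma 6.** *For each perturbation $h$, the formula $\varphi_h(a)=\sum_{w\in P}a(w)\varphi_h(w)$ defines a unital homomorphism $\varphi_h:\ell^1(P)\to T$. If $h$ and $h'$ have terms in $\mathcal N_k(J_0)$, then $\varphi_h(a)-a\in\mathcal N_k(J_0)$, and*
$$\varphi_h(a)-\varphi_{h'}(a)=\sum_n(\partial_na)\star(h_n-h'_n),\tag{6}$$
*where $\star$ is formed from $h$ and $h'$. The sum in (6) is finite.*

*Proof.* For $w\in P$, telescoping gives
$$\varphi_h(w)-\varphi_{h'}(w)=\sum_n\ \sum_{\substack{u,v\in P\\w=ux_nv}}\varphi_h(u)(h_n-h'_n)\varphi_{h'}(v).$$
As $w$ varies, the terms on the right form a summable family, by Lemma 4 with $Z=P\times P$. Taking $h'=0$ shows that $(\varphi_h(w))_{w\in P}$ is summable. By Lemma 2, $\varphi_h$ is therefore a unital homomorphism from $\ell^1(P)$ to $T_k$. Multiplying the displayed identity by $a(w)$ and summing gives (6).

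Finally, $\varphi_h(a)-a$ is the sum of the terms
$$a(u_0x_{n_1}u_1\cdots x_{n_r}u_r)\;u_0h_{n_1}u_1\cdots h_{n_r}u_r\qquad(1\le r<2^k,\ u_t\in P).$$
Put $X=\Pi\bullet\sum_n|h_n|\in\mathcal N_k(J_0)$. Then, entrywise and coefficientwise,
$$|\varphi_h(a)-a|\le\|a\|_1\,(X+X^2+\dots+X^{2^k-1}).$$
Hence $\varphi_h(a)-a\in\mathcal N_k(J_0)$. ∎

The next lemma is a formal version of the constant rank theorem.

**Lemma 7.** *Let $b_1,\dots,b_s\in\ell^1(P)$.*

*(i) Suppose that $Db_1,\dots,Db_s$ are linearly independent over $Q_0$. For any $z_1,\dots,z_s\in\mathcal N(J_0)$ there is a perturbation $h$ with $\varphi_h(b_l)=b_l+z_l$ for all $l$.*

*(ii) Suppose that $a\in\ell^1(P)$ and that $Da$ lies in the $Q_0$-span of $Db_1,\dots,Db_s$. If $\varphi_h(b_l)=\varphi_{h'}(b_l)$ for all $l$, then $\varphi_h(a)=\varphi_{h'}(a)$.*

*Proof.* (i) Consider the right $Q_0$-linear map
$$(c_n)\mapsto\Big(\sum_n(\partial_nb_l)\,c_n\Big)_{l\le s}$$
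from the finitely supported sequences in $Q_0$ to $Q_0^s$. It is onto. Otherwise some nonzero functional $(y_l)\mapsto\sum_lq_ly_l$ would vanish on its range, which would give $\sum_lq_lDb_l=0$. Since $J_0\cong Q_0$ as a left module, every system
$$\sum_n(\partial_nb_l)\bullet c_n=y_l\qquad(1\le l\le s)\tag{7}$$
with $y_l\in J_0$ has a finitely supported solution in $J_0$.

Choose $k$ with all $z_l\in\mathcal N_k(J_0)$. Suppose that $h$ has terms in $\mathcal N_k(J_0)$ and that the errors
$$e_l=b_l+z_l-\varphi_h(b_l)$$
all lie in $F_d$. For $d=1$ we can take $h=0$.

By Lemma 6, the entries of the $e_l$ lie in $J_0$. Solve (7) at each of the finitely many positions $0\le i<j<2^k$ with $j-i\ge d$. This gives a perturbation $c$ with terms in $F_d\cap\mathcal N_k(J_0)$ such that $\sum_n(\partial_nb_l)\bullet c_n=e_l$ for all $l$. By (6), applied to $h+c$ and $h$, and by Lemma 5,
$$\varphi_{h+c}(b_l)-\varphi_h(b_l)\equiv e_l\pmod{F_{d+1}}.$$
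So the errors of $h+c$ lie in $F_{d+1}$. Since $F_{2^k}=0$, finitely many steps complete the proof.

(ii) Write $Da=\sum_lq_lDb_l$, and form $\star$ from $h$ and $h'$. By (6) and Lemma 5,
$$\varphi_h(a)-\varphi_{h'}(a)=\sum_lq_l\star\Big(\sum_n(\partial_nb_l)\star(h_n-h'_n)\Big)=\sum_lq_l\star\big(\varphi_h(b_l)-\varphi_{h'}(b_l)\big)=0.\qquad∎$$

We can now perturb all the generators at once, with no restriction on the sizes of the perturbations or on their indices of nilpotency.

**Proposition 8.** *For every sequence $(z_n)_{n\ge1}$ in $\mathcal N(J_0)$ there is a unital homomorphism $\Theta:\ell^1(P)\to T$ such that*
$$\Theta(x_n)=x_n+z_n\quad(n\ge1),\qquad\Theta(a)-a\in\mathcal N(J_0)\quad(a\in\ell^1(P)).$$

*Proof.* The $Dx_n$ are the standard unit vectors, so they are linearly independent. By Zorn's lemma there is a set $\mathfrak B\subset\ell^1(P)$, containing every $x_n$, such that $(Db)_{b\in\mathfrak B}$ is a basis of the $Q_0$-span of $D(\ell^1(P))$. Put $z_b=z_n$ if $b=x_n$, and $z_b=0$ for all other $b\in\mathfrak B$.

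For $a\in\ell^1(P)$, let $\mathfrak B(a)$ be the finite set of $b$ that occur in the expansion of $Da$ in this basis. Call a perturbation $h$ *good for $a$* if $\varphi_h(b)=b+z_b$ for all $b\in\mathfrak B(a)$. By Lemma 7(i), any finitely many elements of $\ell^1(P)$ have a common good perturbation. By Lemma 7(ii), the element
$$\Theta(a):=\varphi_h(a)\qquad(h\text{ good for }a)$$
does not depend on $h$.

Given $a,a'\in\ell^1(P)$ and $\lambda\in\mathbb C$, choose one $h$ that is good for $a$, $a'$, $a+\lambda a'$ and $aa'$. Since $\varphi_h$ is a homomorphism,
$$\Theta(a+\lambda a')=\Theta(a)+\lambda\Theta(a'),\qquad\Theta(aa')=\Theta(a)\Theta(a').$$
The remaining assertions follow from Lemma 6 and $\mathfrak B(x_n)=\{x_n\}$. ∎

## 5. A representation of $T$ on Hilbert space

Call a function $\omega:G\to[0,\infty]$ *decreasing* if $\omega(ug)\le\omega(g)$ for all $u\in P$ and $g\in G$. Suprema and infima of decreasing functions are decreasing. A **weight** is a decreasing function with values in $(0,\infty)$ and with $\omega(1)=1$.

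For $M\in Q$ with $M\ge0$, and weights $\omega,\omega'$, put
$$[M;\omega,\omega']=\sum_{(f,f')\in\operatorname{supp}M}M(f,f')\,\frac{\omega(f)}{\omega'(f'^{-1})}\in[0,\infty].$$

**Lemma 9.** *Let $M\in Q$ with $M\ge0$. Let $\omega_0,\dots,\omega_{N-1}$ be weights, let $E\subset G$ be finite, and let $\varepsilon>0$. There are weights $\omega'_0,\dots,\omega'_{N-1}$, with $\omega'_i=\omega_i$ on $E$, such that for all $i<j$:*

*(i) $[M;\omega'_i,\omega'_j]<\infty$;*

*(ii) $[M';\omega'_i,\omega'_j]\le[M';\omega_i,\omega_j]+\varepsilon$ whenever $0\le M'\le M$.*

*Proof.* We may assume that $1\in E$. Put $Z=\operatorname{supp}M$ and $S=P\,(E\cup\operatorname{row}Z)$. The set $S$ is well ordered, and $PS=S$. Fix $c:G\to(0,\infty)$ with $\sum_gc(g)\le\varepsilon$.

*Step 1: raising the weights outside $S$.* For $f\in G$ define
$$\sigma_f(g)=\max\Big\{\frac{M(f,f')}{c(f')}:\ f'\in Z(f),\ f'^{-1}\in Pg\Big\},\qquad\max\emptyset=0.$$
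The maximum is over a finite set, because $f'u=g^{-1}$ has finitely many solutions in $Z(f)\times P$, by (N1). The function $\sigma_f$ is decreasing, since $Pug\subset Pg$ for $u\in P$. It is nonzero at only finitely many points of $S$, because $f'ug=1$ has finitely many solutions in $Z(f)\times P\times S$.

Enumerate $G=\{g_1,g_2,\dots\}$. We can choose $\eta_n>0$ so that
$$\eta_n\sigma_{g_n}\le\min_i\omega_i\quad\text{on }S\cup\{g_1,\dots,g_n\}.$$
Then $\sigma=\sup_n\eta_n\sigma_{g_n}$ is decreasing, is finite everywhere, and is at most $\min_i\omega_i$ on $S$.

Replace each $\omega_i$ by the weight $\max(\omega_i,\sigma)$. This changes no value on $S$, and $S\supset E\cup\operatorname{row}Z$. So none of the sums $[M';\omega_i,\omega_j]$ with $0\le M'\le M$ increases, and it suffices to prove the lemma for the new weights. They satisfy
$$\sum_{f'}\frac{M(f,f')}{\omega_j(f'^{-1})}<\infty\qquad\text{for all }f\text{ and }j,\tag{8}$$
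since for $f=g_n$ the sum is at most $\varepsilon/\eta_n$.

*Step 2: lowering the weights on $S$.* We define decreasing functions $\tau_{N-1},\dots,\tau_0:G\to(0,\infty]$, in this order, each finite exactly on $S$. Write $\mu_j=\min(\omega_j,\tau_j)$.

Suppose that $\tau_j$ has been defined for all $j>i$. Put
$$R_i(f)=\sum_{j>i}\sum_{f'}\frac{M(f,f')}{\mu_j(f'^{-1})}.$$
This is finite by (8). Indeed, $\mu_j$ is positive, $\mu_j=\omega_j$ outside $S$, and $Z(f)^{-1}\cap S$ is finite by (N1). Define
$$\tau_i(g)=\min\Big\{\frac{c(f)}{1+R_i(f)}:\ f\in S,\ g\in Pf\Big\},\qquad\min\emptyset=\infty.$$
The minimum is over a finite set by (N1), so $\tau_i>0$. The function $\tau_i$ is decreasing, and it is finite exactly on $PS=S$. For $f\in S$ we have $\tau_i(f)R_i(f)\le c(f)$. Hence
$$\sum_{(f,f')\in Z}M(f,f')\,\frac{\tau_i(f)}{\mu_j(f'^{-1})}\le\varepsilon\qquad(i<j).\tag{9}$$

Choose $t\ge1$ so large that $t\tau_i\ge\omega_i$ on $E$ for all $i$, and put $\omega'_i=\min(\omega_i,t\tau_i)$. These are weights, and $\omega'_i=\omega_i$ on $E$. Since $\omega'_i\le t\tau_i$ and $\omega'_j\ge\mu_j$, (9) gives (i).

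For each $g$, either $\omega'_j(g)=\omega_j(g)$, or $\omega'_j(g)=t\tau_j(g)\ge t\mu_j(g)$. In both cases
$$\frac{\omega'_i(f)}{\omega'_j(g)}\le\frac{\omega_i(f)}{\omega_j(g)}+\frac{\tau_i(f)}{\mu_j(g)}.$$
Together with (9), this gives (ii). ∎

**Proposition 10.** *There are weights $(\omega_i)_{i\in I}$ such that, for every $k\ge1$,*
$$\|z\|_{(k)}:=\sup_{i<_kj}\,[\,|z|;\omega_i,\omega_j]$$
*is finite for all $z\in J_0$, and the finitely supported series are dense in $J_0$ for this norm.*

*Proof.* Fix a bijection $\kappa:\Gamma\to\{1,2,\dots\}$ and an enumeration of $\mathcal M$. Let $M_k$ be the sum of the first $k$ members of $\mathcal M$, multiplied coefficientwise by $\kappa$. Then $M_k\in Q$ and $0\le M_1\le M_2\le\cdots$. Fix finite sets $E_1\subset E_2\subset\cdots$ with union $G$.

We construct weights $\omega^{(k)}_i$ that are $2^k$-periodic in $i$, starting from $\omega^{(0)}_i\equiv1$. At stage $k\ge1$, apply Lemma 9 to the weights $\omega^{(k-1)}_i$ with $0\le i<2^k$, taking $M=M_k$, $E=E_k$ and $\varepsilon=2^{-k}$. Extend the resulting weights periodically. By periodicity and Lemma 9(i),
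$$C_k:=\sup_{i<_kj}\,[M_k;\omega^{(k)}_i,\omega^{(k)}_j]<\infty.$$

For fixed $i$ and $g$, the sequence $\omega^{(k)}_i(g)$ is eventually constant. Its limit defines a weight $\omega_i$.

If $l>k$, then $M_k\le M_l$, and $i<_kj$ implies $i<_lj$. By Lemma 9(ii) and periodicity, stage $l$ increases the sum attached to $M_k$ and a pair $i<_kj$ by at most $2^{-l}$. Fatou's lemma now gives
$$[M_k;\omega_i,\omega_j]\le C_k+1\qquad(i<_kj).$$

Given $z\in J_0$ and $k$, choose $m\ge k$ with $\kappa|z|\le M_m$. Then $\|z\|_{(k)}\le C_m+1$. Moreover, the part of $z$ supported on $\{\kappa>n\}$ has norm at most $(C_m+1)/n$. ∎

Fix these weights, and put
$$H_i=\Big\{\xi:G\to\mathbb C:\ \sum_g|\xi(g)|^2\omega_i(g)^2<\infty\Big\},\qquad H=\bigoplus_{i\in I}H_i.$$
The Hilbert space $H$ is separable.

Since $\omega_i$ is decreasing, each $u\in P$ acts on $H_i$ as a contraction by $\delta_g\mapsto\delta_{ug}$. So each $a\in\ell^1(P)$ acts on every $H_i$, and diagonally on $H$, with norm at most $\|a\|_1$.

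For $i<j$, let the monomial $fpf'$ act from $H_j$ to $H_i$ by
$$\xi\mapsto\xi(f'^{-1})\,\delta_f.$$
This operator has norm $\omega_i(f)/\omega_j(f'^{-1})$. We have $i<_kj$ for large $k$. So by Proposition 10, each $z\in J_0$ defines an operator $H_j\to H_i$ by an absolutely convergent series, of norm at most $[\,|z|;\omega_i,\omega_j]$.

A matrix $z\in\mathcal N_k(J_0)$ therefore defines a block diagonal operator $\pi(z)$ on $H$. Estimating each block by the sum of the norms of its entries gives
$$\|\pi(z)\|\le\sum_{0\le i<j<2^k}\|z_{ij}\|_{(k)}<\infty.\tag{10}$$

The operators attached to monomials compose according to (2), and absolutely convergent series may be multiplied term by term. We have thus defined a unital homomorphism
$$\pi:T\to\mathcal B(H).$$

Let $\mathcal R$ be the norm closure of $\pi(\mathcal N(J_0))$. By (10) and the density statement in Proposition 10, $\mathcal R$ is separable. Hence so is $\overline{\pi(T)}$.

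Since $\omega_i(1)=1$, the vectors $\delta_1\in H_i$, for $i\in I$, are orthonormal. Identify their closed span with $\ell^2(I)$. The matrix $pW_k$, with entries $(W_k)_{ij}\,p$, belongs to $\mathcal N_k(J_0)$, and $\pi(pW_k)=W_k\oplus0$. By (1),
$$V:=W\oplus0\in\mathcal R,\qquad\rho(V)=1.\tag{11}$$

## 6. Proofs of the main results

**Proof of Theorem (a).** Choose a countable set $\mathcal D\subset\mathcal N(J_0)$ with $\pi(\mathcal D)$ dense in $\mathcal R$. Let $(d_n)$ list each element of $\mathcal D$ infinitely often, and put $t_n=n(1+\|x_n\|_A)$. Proposition 8 gives a homomorphism $\Theta$ with
$$\Theta(x_n)=x_n+t_nd_n.$$
Let $\theta$ be the restriction of $\pi\circ\Theta$ to $A$. The elements $a_n=x_n/t_n$ satisfy
$$\|a_n\|_A\le1/n,\qquad\|\theta(a_n)-\pi(d_n)\|\le1/n.$$
Every element of $\mathcal R$ is the limit of a subsequence of $(\pi(d_n))$. Hence $\mathcal R\subset\mathfrak S(\theta)$. By (11), $\mathfrak S(\theta)$ contains the operator $V$, which has spectral radius $1$. ∎

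**Proof of Theorem (b).** Let $B_0=\overline{\theta(A)}$. This is a separable unital Banach algebra, and it contains $\mathcal R$. Since $V$ is not quasinilpotent, it is not in the Jacobson radical of $B_0$. So there is a primitive ideal $\mathfrak p$ of $B_0$, necessarily closed, with $V\notin\mathfrak p$.

Let $B=B_0/\mathfrak p$, and let $\psi:A\to B$ be $\theta$ followed by the quotient map. Then $B$ is separable, unital and primitive, and $\psi$ has dense range. The separating space of $\psi$ contains $V+\mathfrak p\ne0$. So $\psi$ is discontinuous.

It remains to prove that $\psi$ is injective. Suppose that $a\ne0$ and $\theta(a)\in\mathfrak p$. Write $\Theta(a)=a+y$ with $y\in\mathcal N(J_0)$. Let $z\in\mathcal N(J_0)$, and choose $k$ with $y,z\in\mathcal N_k(J_0)$.

On $\mathcal N_k(J_0)$, left multiplication $L_a$ is the entrywise $\bullet$-action of the nonzero element $\sum_ua(u)(u,1)$ of the division ring $Q_0$. So $L_a$ is invertible, and its inverse preserves the filtration given by the $F_d$. Left multiplication $L_y$ raises this filtration, so $L_a^{-1}L_y$ is nilpotent. Thus $L_a+L_y$ is invertible, and $z=\Theta(a)z'$ for some $z'\in\mathcal N_k(J_0)$.

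Since $\pi(z')\in\mathcal R\subset B_0$, we get $\pi(z)=\theta(a)\pi(z')\in\mathfrak p$. As $z$ was arbitrary and $\mathfrak p$ is closed, $\mathcal R\subset\mathfrak p$. This contradicts $V\notin\mathfrak p$. ∎

**Proof of the Corollary.** Let $A$ be the noncommutative disc algebra on countably many generators, that is, the norm closure of $\mathbb C[P]$ acting by left translations on $\ell^2(P)$. Each $X\in A$ is left convolution by $X\delta_1$, and $|(X\delta_1)(w)|\le\|X\|$ for all $w\in P$. There are $2^{d-1}$ words of degree $d\ge1$ in $P$. Therefore
$$X\mapsto\sum_{w\in P}4^{-\deg w}\,(X\delta_1)(w)\,w$$
is an injective homomorphism from $A$ into $\ell^1(P)$ whose range contains $\mathbb C[P]$. So the Theorem applies to $A$.

The resulting algebra $B$ is a quotient of a closed subalgebra of $\mathcal B(H)$ by a closed ideal. Every such quotient is isometrically isomorphic to a norm-closed algebra of Hilbert space operators [3, §2.3]. ∎
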